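\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\def\zz{{\mathbb Z}}
\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\spc{{\mathfrak s}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\hh{{\mathcal H}}
\def\pp{{\mathcal P}}
\def\oo{{\mathcal O}}
\def\swf{{\mathrm{SWF}}}
\def\unf{{\underline{\mathrm{swf}}^A}}
\def\gr{{\mathrm{gr}}}
\def\hto{{\check{HM}}}
\def\hfrom{{\widehat{HM}}}
\def\hbarr{{\overline{HM}}}
\def\htil{{\widetilde{HM}}}
\def\del{{\partial}}
\def\pf{\noindent{\bf Proof. }}
\def\fin{\hfill$\square$\medskip}

\begin{document}

\title[Floer pro-spectra and monopole Floer homology]{Floer pro-spectra and monopole Floer homology for three-manifolds with $b_1>0$}
\author{Claude}
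\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Seiberg-Witten Floer pro-spectrum for every $spin^c$ three-manifold on which the K-theoretic obstruction of Kronheimer and Manolescu vanishes, and we show that its homology is monopole Floer homology. For an arbitrary $spin^c$ three-manifold, we show that the unfolded Floer spectrum computes monopole Floer homology with fully twisted coefficients. This proves the conjecture of Kronheimer and Manolescu relating their invariants to Heegaard Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{PFP}, Kronheimer and Manolescu attached an $S^1$-equivariant pro-spectrum $\swf$ and a spectrum $\swf_0$ to a three-manifold $Y$ with $b_1(Y)=1$ and a nontorsion $spin^c$ structure $\spc$. This continued the program of Cohen, Jones and Segal \cite{CJS}, which had been carried out for rational homology spheres in \cite{M}. They left two problems open. One was to extend the construction to all $(Y,\spc)$ for which a certain obstruction in K-theory vanishes. The other was their Conjecture~1, which identifies the homology of their invariants with Heegaard Floer homology.

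Khandhawit, Lin and Sasahira \cite{KLS1} later generalized $\swf_0$ to an \emph{unfolded} spectrum $\unf(Y,\spc)$, defined for all $(Y,\spc)$. They predicted that it computes the monopole Floer homology of \cite{KM} with fully twisted coefficients. After earlier work in \cite{Kh, Sas}, Sasahira and Stoffregen \cite{SS} solved the first problem for torsion $\spc$, and conjectured that their spectrum computes the untwisted groups. The comparison with monopole Floer homology was proved for $b_1=0$ by Lidman and Manolescu \cite{LM}. To our knowledge it has remained open for $b_1>0$.

We treat both problems here. Let $Y$ be closed, connected and oriented. Let $\ell\zz$, with $\ell\geq0$, and $\Gamma_\spc$ be the image and the kernel of
$$H^1(Y;\zz)\to\zz,\qquad u\mapsto (u\cup c_1(\spc))[Y].$$
The obstruction of \cite{PFP} vanishes exactly when the triple cup product is zero on $\Gamma_\spc$. We write $H^{S^1}_*$, $cH^{S^1}_*$ and $tH^{S^1}_*$ for Borel, coBorel and Tate homology \cite{GM}, and $\htil$ for the homology of the cone of $U$ on the monopole Floer complex. Our main result is:

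\begin{theorem}\label{main}
Suppose that the triple cup product vanishes on $\Gamma_\spc$, and put $B=H^1(Y;\rr)/\Gamma_\spc$.

a) A metric, a base connection and a framing (Definition~\ref{framing}) determine an $S^1$-equivariant pro-spectrum $\swf=\swf(Y,\spc)$, up to canonical equivalence. It has Thom twists $\swf^\xi$ for $\xi\in K(B)$, and changing these data replaces $\swf$ by a twist. For torsion $\spc$ it is a finite spectrum. For $b_1=1$ and nontorsion $\spc$ it is, up to suspension, the pro-spectrum of \cite{PFP}.

b) For nontorsion $\spc$ there is an equivalence $\swf\simeq\swf^\xi$, where $\xi$ has complex rank $\ell/2$. If the triple cup product vanishes on all of $H^1(Y;\zz)$, then $\xi$ is trivial. Reversing the orientation of $Y$ replaces the finite spectra from which $\swf$ is built by their duals, up to a fixed suspension.

c) There are isomorphisms
$$H^{S^1}_j(\swf)\cong\hto_j(Y,\spc),\qquad cH^{S^1}_j(\swf)\cong\hfrom_j(Y,\spc),$$
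$$tH^{S^1}_j(\swf)\cong\hbarr_j(Y,\spc),\qquad H_j(\swf)\cong\htil_j(Y,\spc),$$
where $j$ is read modulo $\ell$ on the right. The first three commute with $U$.
\end{theorem}

The second result needs no hypothesis on the cup product. Here $c_b$ denotes the balanced perturbation class, which is zero for torsion $\spc$.

\begin{theorem}\label{unfolded}
For every $(Y,\spc)$, the Borel, coBorel and Tate homologies of $\unf(Y,\spc)$ are isomorphic, as $\zz$-graded $\zz[U]$-modules, to the groups $\hto_*$, $\hfrom_*$ and $\hbarr_*$ of $(Y,\spc,c_b)$ with coefficients in the local system $\zz[H^1(Y;\zz)]$.
\end{theorem}

Together with the theorem of Kutluhan, Lee and Taubes \cite{KLT}, this gives the remaining part of Conjecture~1 of \cite{PFP}.

\begin{corollary}\label{conj}
If $b_1(Y)=1$ and $\spc$ is nontorsion, then
$$\widehat{HF}_j\cong H_j(\swf_0)\cong H_j(\swf),\qquad HF^+_j\cong H^{S^1}_j(\swf_0)\cong H^{S^1}_j(\swf),$$
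$$HF^-_j\cong cH^{S^1}_j(\swf_0),\qquad HF^\infty_j\cong tH^{S^1}_j(\swf_0).$$
\end{corollary}

\begin{remark}
Homology is reduced and has integer coefficients, Floer groups are not completed, and each isomorphism holds up to an overall shift of degree. Homology theories are extended from finite spectra to spectra by direct limits, and to pro-spectra by inverse limits. This convention matters for coBorel homology. For $S^1\times S^2$ with $\spc$ nontorsion we have $H_*(\swf_0)=0$, so all maps from suspensions of $ES^1_+$ to $H\zz\wedge\swf_0$ are null, although $HF^-\neq0$.
\end{remark}

The difficulty in part (a) is that the spinors form a Hilbert bundle over $B$, with no preferred finite dimensional subbundles. In \cite{SS} such subbundles are built by a delicate analysis. We instead add a complement to the Poincar\'e line bundle, and let the new spinors evolve by a linear equation with no nonzero bounded solutions. The enlarged system lives on a fixed Hilbert space, where the method of \cite{M} applies. The use of spectral sections as framings comes from \cite{Sas, SS}. Adding a complement is analogous to Kragh's use of normal bundles in \cite{Kr}.

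For the comparison we follow the plan of \cite{LM}: critical points and trajectories in the blow-up are matched with their approximations by the implicit function theorem. (See \cite{IRSSV} for a related result on flows in Hilbert space.) We apply that theorem to an integral equation on the space of all bounded paths. There the approximate equations converge in norm, and no asymptotic conditions have to be matched.

We do not compare our spectrum in the torsion case with that of \cite{SS}. When the obstruction is nonzero we prove only Theorem~\ref{unfolded}, and do not construct a twisted spectrum.

\section{Seiberg-Witten trajectories}\label{sec:traj}

Fix a metric and a base connection $A_0$. Let $W$ be the spinor bundle and $b=b_1(Y)$. We write $CSD$ for the Chern-Simons-Dirac functional, perturbed by a closed $2$-form and by a sum $f$ of cylinder functions from the Banach space of \cite[Definition 2.1]{KLS1}. The gradient $(q^0,q^1)$ of $f$ is tame in the sense of \cite{KM}. On each $L^2_j$ it is smooth, with derivatives bounded on bounded sets \cite[Proposition 2.2]{KLS1}. We treat two cases together.
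\begin{enumerate}
\item[(I)] The $2$-form is exact, $\Gamma=\Gamma_\spc$, and the triple cup product vanishes on $\Gamma$.
\item[(II)] The $2$-form is balanced, so that $CSD$ is fully gauge invariant, and $\Gamma=0$.
\end{enumerate}

Put $B=H^1(Y;\rr)/\Gamma$ and let $\pp\to B\times Y$ be the Poincar\'e line bundle. Divide the Coulomb slice by the pointed harmonic maps $Y\to S^1$ with class in $\Gamma$. The quotient consists of triples $(h,a,\phi)$ with $h\in B$, $a\in i\,\mathrm{Im}\,d^*$ and $\phi\in C^\infty(W\otimes\pp_h)$, and $CSD$ is real-valued on it. The projected downward gradient flow is
\begin{equation}\label{sw}
\begin{split}
-(\dot h+\dot a)&=*da+\pi(\nu+\tau(\phi,\phi)+q^0),\\
-\nabla_t\phi&=D_h\phi+\rho(a)\phi+q^1+\theta\phi;
\end{split}
\end{equation}
see \cite[Section 2]{KLS1}. Here $D_h$ is the Dirac operator, $\nu$ is a fixed form, $\tau$ is the usual quadratic term, and $\pi$ is the projection to $\ker d^*$. The imaginary function $\theta$ has mean zero and satisfies $d\theta=(1-\pi)(\tau+q^0)$.

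\subsection{Framings}

\begin{definition}\label{framing}
A {\bf framing} consists of a Hermitian bundle $\pp'$ with connection on $B\times Y$, an isometry $\pp\oplus\pp'\cong\cc^n$, and a smooth family of orthogonal projections $\Pi_h$ on $C^\infty(W\otimes\pp'_h)\oplus\cc^r$, for some $r\geq0$. We require $\Pi_h$ to be pseudodifferential of order zero, with the same principal symbol as the positive spectral projection of the twisted Dirac operator $D'_h$.
\end{definition}

When $\Gamma=0$ the bundle $\pp$ is trivial, and we take $n=1$ and $r=0$.

\begin{lemma}\label{exist}
Framings exist in case (I).
\end{lemma}

\pf The space $B$ retracts onto the torus $T=(\Gamma\otimes\rr)/\Gamma$, and a framing over $T$ can be pulled back. Choose any complement $\pp'$. The family $D\oplus D'$ has constant symbol, so $\mathrm{ind}\,D'=-\mathrm{ind}\,D$ in $K^1(T)$. By the index theorem for families, the Chern character of $\mathrm{ind}\,D$ is, up to sign,
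\begin{equation}\label{ch}
\int_Y\Big(\tfrac12c_1(\spc)c_1(\pp)+\tfrac16c_1(\pp)^3\Big).
\end{equation}
The first term vanishes on $T$ by the definition of $\Gamma_\spc$, and the second is the triple cup product. As $K^1(T)$ is torsion-free, $\mathrm{ind}\,D'=0$. A family with zero index has a spectral section \cite[Proposition 1]{MP}, and we take this to be $\Pi$.\fin

Fix a framing and a number $K\geq1$. Extend $D'_h$ by zero on $\cc^r$, and put
$$\Delta_h=(K^2+D_h'^2)^{1/2},\qquad E_h=\Pi\Delta_h\Pi-(1-\Pi)\Delta_h(1-\Pi),$$
$$\nabla^\Pi=\Pi\nabla\Pi+(1-\Pi)\nabla(1-\Pi).$$
We add to \eqref{sw} an unknown $\phi'\in C^\infty(W\otimes\pp'_h)\oplus\cc^r$ and the equation
\begin{equation}\label{aux}
\nabla^\Pi_t\phi'+E_h\phi'=0.
\end{equation}
The connection $\nabla^\Pi$ is unitary and commutes with $\Pi$. So for any path $h(t)$ the $L^2$ norms satisfy
\begin{equation}\label{dich}
\tfrac{d}{dt}\|\Pi\phi'\|^2\leq-2K\|\Pi\phi'\|^2,\qquad
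\tfrac{d}{dt}\|(1-\Pi)\phi'\|^2\geq2K\|(1-\Pi)\phi'\|^2.
\end{equation}
Hence $\phi'=0$ on every bounded trajectory: the enlarged system has the same bounded trajectories as \eqref{sw}.

\subsection{The enlarged system}
The pair $\Phi=(\phi,\phi')$ lies in a space that does not depend on $h$. Put
$$\hh=\hh^\rr\oplus\hh^\cc,\qquad \hh^\rr=i\,\mathrm{Im}\,d^*,\qquad \hh^\cc=C^\infty(W)^n\oplus\cc^r.$$
Let $l$ be $*d\oplus D_{A_0}^{\oplus n}\oplus0$, with the eigenvalue $0$ changed to $1$. Let $\hh_j$ be the completion of $\hh$ in the norm $\|v\|_j=\||l|^jv\|_{L^2}$, and fix an integer $k\geq6$.

The operator $D_h\oplus E_h$ differs from $l$ by a symmetric operator of order zero. The connection $\nabla\oplus\nabla^\Pi$ differs from the trivial one by a $1$-form on $B$ with values in operators of order zero. In the resulting term we substitute for $\dot h$ from \eqref{sw}. The system becomes
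$$\dot x+X(x)=0,\qquad X=l+c,\qquad x=(h,a,\Phi)\in B\times\hh_k.$$
It is $S^1$-equivariant, and has the following properties for each integer $j\geq k-1$.
\begin{enumerate}
\item[(A)] The map $c:B\times\hh_j\to\rr^b\times\hh_j$ is smooth, and it and its derivatives are bounded on bounded sets.
\item[(B)] The $\hh^\cc$-component of $c$ is $M(x)\Phi$. Here $M$ is a smooth map, with the same bounds, from $B\times\hh_j$ to the bounded real-linear operators on $\hh^\cc_i$, for any $0\leq i\leq j$. If $\Phi=0$ and the $\rr^b$-component of $c(x)$ is zero, then $M(x)$ is Hermitian on $\hh^\cc_0$.
\end{enumerate}
Property (A) follows from Sobolev multiplication. For (B), write $q^1=\big(\int_0^1d_\phi q^1(h,a,t\phi)\,dt\big)\phi$. The integrand is $L^2$-symmetric, so its bounds on $L^2_j$ give bounds on $L^2_i$ by duality and interpolation. The only terms of $M$ which are not symmetric are $\theta$ and the connection term. The first vanishes when $\phi=0$, because $f$ is gauge invariant. The second is linear in $\dot h$. Complex linearity at $\Phi=0$ follows from equivariance.

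\subsection{Approximation}
A \emph{cut-off} consists of a finite sum $V$ of eigenspaces of $l$, and a function $p$ of $l$ with $0\leq p\leq1$ and image in $V$. Suppose that $p=1$ on the eigenvalues in $[-\lambda,\lambda]$. The phrases ``$p$ large'' and ``$p\to\infty$'' refer to $\lambda$. Letting $p$ act trivially on $B$ and $\rr^b$, put
$$c_p(x)=p\,c(px),\qquad M_p(x)=pM(px)p,\qquad X_p=l+c_p.$$
Then $X_p$ is tangent to $B\times V$. When $p$ is the projection to $V$, its restriction is the usual finite dimensional approximation.

On a bounded subset of $B\times\hh_k$, the map $c_p-c$ and its first derivative are bounded in $\hh_k$, and are $O(1/\lambda)$ in $\hh_{k-1}$. By interpolation,
\begin{equation}\label{conv}
c_p\to c\ \text{ in $C^1$ on bounded sets, as maps from $\hh_k$ to $\hh_{k-1/2}$.}
\end{equation}
The operator $G=(\del_t+l)^{-1}$ is convolution with a kernel $G(t)$, and the spectral theorem gives $\delta>0$ with
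\begin{equation}\label{green}
\|G(t)\|_{\hh_j\to\hh_{j+\sigma}}\leq C|t|^{-\sigma}e^{-\delta|t|},\qquad0\leq\sigma\leq1.
\end{equation}
Thus $G$ gains half a derivative, both on $L^2(\rr;\hh_j)$ and on the space $C_b(\rr;\hh_j)$ of bounded continuous paths.

\begin{lemma}\label{compact}
Consider a sequence of complete trajectories of $X_p$, with $p\to\infty$, in a bounded subset of $B\times\hh_k$. It is bounded in $\hh_{k+1/2}$, and a subsequence converges locally uniformly in $\hh_k$ to a trajectory of $X$. The same holds for trajectories of $X$, and these are bounded in every $\hh_j$.
\end{lemma}

\pf Write $x=(h,v)$, and let $g$ be the $\hh$-component of $c_p(x)$. Then $v=-Gg$, so $v$ is bounded in $\hh_{k+1/2}$ and $\dot x$ in $\hh_{k-1/2}$. Hence $x$ is uniformly $\frac12$-H\"older in $\hh_k$, and we apply the Arzel\`a-Ascoli theorem and \eqref{conv}. For a trajectory of $X$, the path $g$ is also $\frac12$-H\"older in $\hh_k$. The formula
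$$-lv(t)=g(t)+\int lG(t-t')\big(g(t')-g(t)\big)\,dt'$$
then bounds $v$ in $\hh_{k+1}$, and we iterate.\fin

\section{The construction of $\swf$}\label{sec:swf}

\subsection{The Conley index}
Let $N\subset B\times\hh_k$ be closed, bounded and $S^1$-invariant, and let $S$ be the union of the complete trajectories of $X$ in $N$. We call $S$ \emph{isolated} if it lies in the interior of $N$. By Lemma~\ref{compact}, for large $p$ the set $N\cap(B\times V)$ then isolates an invariant set $S_p$ of $X_p$. Let $I(S_p)$ be its equivariant Conley index and $V^-$ the negative part of $V$. As in \cite{M}, define the finite spectrum
$$J(S)=\Sigma^{-V^-}I(S_p).$$

Two large cut-offs are joined by a segment of large cut-offs in a common $V$. Enlarging $V$ multiplies the flow by the linear flow of $l$. By the continuation theorem \cite{Sa}, $J(S)$ is therefore independent of $p$, $V$ and $N$, up to canonical equivalence. Lemma~\ref{compact} also shows that Morse decompositions of $S$ persist in $S_p$. So there are maps $J(S')\to J(S)$ for attractors $S'\subset S$, and $J(S)\to J(S'')$ for repellers. The lemma holds uniformly in compact families of equations, so these spectra and maps are invariant under continuation.

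\subsection{Taking limits}
For the rest of this section we are in case (I). Near any point, the critical set of $CSD$ lies in a finite dimensional smooth submanifold, since $dX$ is Fredholm. By Sard's theorem the critical values have measure zero. They form a closed set, because the critical set is compact modulo gauge.

For regular values $v<w$, let $S(v,w)$ be the union of the bounded trajectories on which $v\leq CSD\leq w$. These have energy at most $w-v$, so by \cite[Theorem 10.7.1]{KM} the set $S(v,w)$ is bounded modulo $H^1(Y;\zz)/\Gamma$. This group is trivial or infinite cyclic, and in the second case its generator changes $CSD$ by a nonzero constant. Hence $S(v,w)$ is bounded. It is isolated by the intersection of $\{v\leq CSD\leq w\}$ with a large ball. Put $J(v,w)=J(S(v,w))$.

Increasing $w$ gives attractor maps, and increasing $v$ gives repeller maps. We define
$$\swf(Y,\spc)=\big\{\mathrm{colim}_{w\to\infty}J(v,w)\big\}_{v\to-\infty}.$$
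As in \cite{PFP}, this is a pro-object in the category of spectra modulo phantom maps. For torsion $\spc$ the system is eventually constant. For $b=1$ and nontorsion $\spc$ we have $\Gamma=0$, and this is the definition in \cite{PFP}, apart from the suspension caused by our treatment of the eigenvalue $0$.

\subsection{Invariance}
Consider a compact family of data, and a regular value $v$ for one member. Then $v$ and its translates by the period of $CSD$ are regular for all nearby members. For nontorsion $\spc$, continuation identifies the cofinal systems formed with these levels. The identification does not depend on $v$, because continuation commutes with attractor and repeller maps. For torsion $\spc$ we use one very low and one very high level. The perturbation and $K$ vary in convex sets, so $\swf$ is canonically independent of them. It is also unchanged along paths of metrics, base connections and framings. (For the variation of $l$ with the metric, see \cite[Section 7]{M}.)

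\subsection{Changing the framing}
Let $F$ be a subbundle of $B\times\cc^m$. Add $\cc^m$ to the framing, and let $\Pi$ project it onto $F^\perp$. This appends a linear flow which expands $F$ and contracts $F^\perp$. Each Conley index is replaced by the Thom space of $F$ over an index pair. We call the result $\swf^F$, and put $\swf^{F-\cc^i}=\Sigma^{-\cc^i}\swf^F$.

Now take two framings. Adding a trivial summand to $\pp'$, with $\Pi$ the positive projection of $l$ on it, does not change $J(S)$. After such additions the two embeddings of $\pp$ are homotopic, so we may assume that the framings differ only in $\Pi$. Up to homotopy a framing is determined by its restriction to $T$, where $\Pi$ may be taken to be a spectral section. Any two spectral sections contain a third one with finite codimension \cite{MP, DZ}. It thus suffices to treat $\Pi=\Pi_0\oplus F$, with $F$ of finite rank. Embed $F$ in $\cc^m$ and rotate the two copies of $F$ into each other. This is a homotopy from $\Pi_0\oplus\cc^m$ to $\Pi\oplus F^\perp$, so
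$$\swf(\Pi_0)\simeq\swf(\Pi)^F.$$

The proof of Lemma~\ref{exist} also gives a family of framings over any path of metrics and base connections. This completes the proof of Theorem~\ref{main}(a).

\subsection{Periodicity and duality}
Let $\spc$ be nontorsion, and let $u$ generate $H^1(Y;\zz)/\Gamma$. Choose $\pp'$ and the isometry to be pulled back from the Picard torus $T\times S^1$. Translation of $B$ by $u$ commutes with cut-offs and shifts $CSD$ by a constant. It identifies the flows for $\Pi$ and $u^*\Pi$. Hence $\swf\simeq\swf^\xi$, where $\pm\xi$ is the difference class of $\Pi$ and $u^*\Pi$. The same argument applies to any twist, and so to any framing.

This difference class is the higher spectral flow of $D'$ around $S^1$, which is the component of $\mathrm{ind}\,D'\in K^1(T\times S^1)$ in $K^0(T)$ \cite{DZ}. By \eqref{ch} its Chern character has two terms. The rank is $\pm\ell/2$, and the other term is the form $(u_1,u_2)\mapsto\pm(u\cup u_1\cup u_2)[Y]$. Replacing $u$ by $-u$ if necessary gives the periodicity statement.

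Reversing the orientation of $Y$ and replacing $\Pi$ by $1-\Pi$ changes the signs of $CSD$ and $X$. On the parallelized manifold $B\times V$, the Conley indices of a flow and its reverse are $(\rr^b\oplus V)$-dual, and attractor maps are dual to repeller maps \cite{Co, KLS2}. So $J(v,w)$ for $Y$ is dual to $J(-w,-v)$ for $-Y$, up to a fixed suspension. This proves Theorem~\ref{main}(b).

\section{Approximation in the blow-up}\label{sec:blow}

We return to both cases (I) and (II). From now on $f$ is generic, hence admissible in the sense of \cite{KM}.

\subsection{The monopole Floer complex}
The \emph{blow-up} is the space of $(h,a,s,\psi)$ with $s\geq0$ and $\|\psi\|_0=1$, modulo $S^1$. The blow-down map is $\Phi=s\psi$. The flow lifts to
\begin{equation}\label{blow}
\dot s=-\langle(l+M)\psi,\psi\rangle s,\qquad
\dot\psi=-(l+M)\psi+\langle(l+M)\psi,\psi\rangle\psi,
\end{equation}
where $\langle\,,\rangle$ is the real $L^2$ product. The same formulas with $M_p$ lift $X_p$. Let $\psi'$ be the auxiliary part of $\psi$. On the invariant submanifold $\{\psi'=0\}$ these are the equations of \cite{KM}, in Coulomb gauge on each slice, on the cover with deck group $H^1(Y;\zz)/\Gamma$.

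We recall some facts from \cite[Sections 12--16, 22]{KM}. The zeros in $\{\psi'=0\}$ are the irreducible critical orbits (\emph{interior} zeros) and, for each reducible critical point $\alpha$, the eigenlines of the perturbed Dirac operator $D_\alpha$. Its eigenvalues are simple and nonzero. A zero is \emph{boundary-stable} or \emph{boundary-unstable} according as the eigenvalue is positive or negative. On our cover there is a grading $\gr$ with values in $\zz$. It increases by $2$ from each eigenvalue to the next, except across $0$, where it increases by $1$.

The trajectories from $\fa$ to $\fb$ form a regular moduli space of dimension $\gr\,\fa-\gr\,\fb$. The exception is the \emph{obstructed} case, with $\fa$ boundary-stable and $\fb$ boundary-unstable, where the dimension is one greater. In particular $\gr$ never increases along a trajectory. An irreducible trajectory cannot start at a boundary-stable zero or end at a boundary-unstable one. The reducible trajectories form regular moduli spaces within $\{s=0\}$. These have codimension one in the full moduli space if $\fa$ is boundary-unstable and $\fb$ is boundary-stable.

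Choose a generic smooth section of $W\otimes\pp$ over the product of the Picard torus and $Y$. Pairing $\psi$ with it gives a section $\zeta$ of the canonical line bundle on the blow-up, such that $\gamma\mapsto\zeta(\gamma(0))$ is transverse to zero on all moduli spaces. We call a trajectory \emph{counted} if it lies in a moduli space of dimension one, or if it lies in one of dimension two and $\zeta(\gamma(0))=0$. For reducible trajectories this refers to the reducible moduli space.

The complex $\check C$ is generated by the interior and boundary-stable zeros. Its differential and its $U$ map are given by universal formulas in the signed numbers of counted trajectories; see \cite[Section 22]{KM} and \cite[Section 4.11]{KMOS}. The same is true of $\hat C$ and $\bar C$.

Let $S$ be an isolated invariant set which is a single critical orbit, a set $S(v,w)$, or a set containing all bounded trajectories that start at its critical points. The zeros over $S$ generate subquotient complexes $\check C(S)$, $\hat C(S)$ and $\bar C(S)$. Theorems~\ref{main}(c) and \ref{unfolded} will follow from:

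\begin{theorem}\label{local}
The Borel homology and cohomology of $J(S)$ are isomorphic, as $\zz[U]$-modules, to the homology and cohomology of $\check C(S)$. For a countable family of sets $S$, the isomorphisms can be chosen to commute with attractor and repeller maps. Moreover, $H_*(J(S))$ is the homology of the cone of $U$ on $\check C(S)$.
\end{theorem}

\subsection{A chart}\label{sec:chart}
Fix $S$. Choose $d$ so large that, over $S$, all interior and boundary-stable zeros have $\gr\geq2-d$, and all interior and boundary-unstable zeros have $\gr\leq d-2$. Call the finitely many zeros with $|\gr|\leq d$ \emph{middle} zeros. For each reducible $\alpha\in S$, choose $\mu^-_\alpha<0<\mu^+_\alpha$ outside the spectrum of $D_\alpha$, so that the middle zeros over $\alpha$ are those with eigenvalue in $(\mu_\alpha^-,\mu_\alpha^+)$.

Let $Z$ be the union of the middle zeros and the counted trajectories between them. It is a compact union of finitely many points and curves. Let $B_0\subset B$ be a compact deformation retract containing the projection of $S$. Write $(\,,)$ for the Hermitian $L^2$ product. For an open and dense set of unit vectors $\Upsilon\in\hh^\cc$, we have $(\psi,\Upsilon)\neq0$ on $Z$, and the component of $\Upsilon$ in $C^\infty(W\otimes\pp_h)$ is nonzero for all $h\in B_0$. Fix such an $\Upsilon$ which is a finite sum of eigenvectors of $l$.

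On the set $\oo=\{(\psi,\Upsilon)\neq0\}$, rescale $s$ and $\psi$ so that $\psi=\Upsilon+\eta$ with $(\eta,\Upsilon)=0$. Then $(h,a,s,\eta)$ are coordinates, in which
\begin{equation}\label{chart}
\dot s=-(\mathrm{Re}\,\kappa)s,\qquad\dot\eta=-(l+M-\kappa)\psi,\qquad\kappa=((l+M)\psi,\Upsilon).
\end{equation}
We allow $s<0$, and lift $h$ to $\rr^b$. The vector field is then again of the form $l+c$ on a Hilbert space. The new $l$ is an invertible finite rank modification of the compression of the old one, and the new $c$ satisfies (A). Replacing $M$ by $M_p$ gives $X_p$, and \eqref{conv} holds for the same reason as before. We keep the notation $l,c,c_p,G$ in the chart.

The choices so far do not depend on $K$. We now fix $K$ larger than all $|\mu^\pm_\alpha|$ and larger than $\sup_Z|\kappa|$.

Call an operator \emph{hyperbolic} if it has no imaginary spectrum, and call a zero hyperbolic if $dX$ is. The operators $l+L$ with $L$ bounded form a convex set. So the determinant lines of the operators $\del_t+dX(\gamma)$ can be oriented as follows: for each zero $\fa$ choose an orientation for a path from $dX(\fa)$ to $l$, and then use concatenation. In finite dimensions this amounts to orienting the unstable manifolds \cite[Section 2.2]{LM}. The next statement is proved in the appendix.

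\begin{proposition}\label{gauge}
The middle zeros are hyperbolic. For a path $\gamma$ in $\oo$ between middle zeros $\fa$ and $\fb$, the operator $\del_t+dX(\gamma)$ has index $\gr\,\fa-\gr\,\fb$. Along a counted trajectory it is surjective, and its kernel is the tangent space to the moduli space. (For reducible trajectories this is meant within $\{s=0\}$.) The orientations at the middle zeros can be chosen so that the signs of counted trajectories are those of \cite{KM}.
\end{proposition}

\subsection{Persistence of trajectories}

\begin{lemma}\label{linear}
Let $L(t)$ be a norm-continuous path of bounded operators on $\hh_k$, with limits $L_\pm$ such that $l+L_\pm$ are hyperbolic. Then $1+GL$ is Fredholm on $C_b(\rr;\hh_k)$ and on $L^2(\rr;\hh_k)$, with the same kernel and isomorphic cokernels. If $L$ is constant, it is invertible on both.
\end{lemma}

\pf For constant $L$, the Fourier transform $(i\omega+l)^{-1}(i\omega+l+L)$ is invertible for each real $\omega$. By Wiener's lemma for kernels with values in a Banach algebra \cite{BP}, the inverse of $1+GL$ is the identity plus convolution with an integrable kernel. It acts on both spaces.

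In general, the kernel and cokernel of $1+GL$ on either space $\mathcal E$ are those of $\mathcal D=\del_t+l+L:G\mathcal E\to\mathcal E$. On $L^2$ this operator is Fredholm \cite[Section 14.2]{KM}. By a Neumann series, $\mathcal D$ agrees near $\pm\infty$ with operators $\mathcal D_\pm$ that have compatible inverses on the two spaces. Let $\chi_\pm$ be cut-off functions supported in these regions and equal to $1$ near $\pm\infty$.

Suppose that $\mathcal Dy=g$ is continuous with compact support. If $y$ is bounded, then $\chi_\pm y=\mathcal D_\pm^{-1}(\chi_\pm g+\dot\chi_\pm y)$ is in $L^2$. If $y\in L^2$, then $y=G(g-Ly)$ is bounded and continuous. So the kernels agree, and such a $g$ is in one image exactly when it is in the other. Such $g$ span both cokernels. In $L^2$ they are dense, and in $C_b$ we may subtract $\sum_\pm\mathcal D(\chi_\pm\mathcal D_\pm^{-1}g)$ from an arbitrary $g$.\fin

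A bounded path is a trajectory of $X_p$ exactly when it is a zero of
$$F_p(x)=x+Gc_p(x),\qquad x\in C_b(\rr;\hh_k).$$
By \eqref{conv} and \eqref{green}, $F_p$ converges to $F=1+Gc$ in $C^1$ on bounded sets.

The next lemma applies to a middle zero in $\oo$. It also applies to a reducible critical point $\alpha$ in $B\times\hh_k$, where $dX$ is symmetric and invertible.

\begin{lemma}\label{zeros}
A hyperbolic zero $\fa$ has a neighborhood $\mathcal U$ with the following properties for large $p$. The only complete trajectory of $X_p$ in $\mathcal U$ is a hyperbolic zero $\fa_p$, and $\fa_p\to\fa$. Every trajectory $x:I\to\mathcal U$ of $X_p$, on any interval, satisfies
$$\int_I\|x-\fa_p\|_k^2\,dt\leq C,$$
with $C$ independent of $I$ and $p$. The same holds for $X$.
\end{lemma}

\pf By Lemma~\ref{linear} and the inverse function theorem, $F_p$ has a unique zero near the constant path $\fa$, and it is nondegenerate. By uniqueness it is translation invariant.

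For the estimate we may assume that $I$ is compact. Let $y=\chi\cdot(x-\fa_p)$, where $\chi$ is supported in $I$ and equals $1$ outside unit intervals at the ends. Then
$$(\del_t+l+dc(\fa))y=\dot\chi\cdot(x-\fa_p)+e,\qquad\|e(t)\|_{k-1/2}\leq\epsilon\|y(t)\|_k.$$
By \eqref{conv}, $\epsilon$ is as small as we like if $\mathcal U$ is small and $p$ is large. Apply $G$, invert $1+G\,dc(\fa)$ on $L^2$, and absorb the term $e$.\fin

We normalize trajectories $x$ near a counted trajectory $\gamma$ as follows. In dimension one, $x(0)$ must lie on a fixed hyperplane through $\gamma(0)$ transverse to $\gamma$. In dimension two, $\zeta(x(0))=0$. If $\gamma$ is reducible, we consider only reducible $x$.

\begin{lemma}\label{persist}
Let $\gamma$ be a counted trajectory between middle zeros $\fa,\fb$. There is $\epsilon>0$ such that, for large $p$, exactly one normalized trajectory $\gamma_p$ of $X_p$ is within uniform distance $\epsilon$ of $\gamma$. It runs from $\fa_p$ to $\fb_p$ in the blow-up of $B\times V$, is regular there, and has the same sign as $\gamma$. After adding a constant to $\gr$, the Morse index of $\fa_p$ is $\gr\,\fa+\dim V^-$.
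\end{lemma}

\pf By Proposition~\ref{gauge} and Lemma~\ref{linear}, the pair consisting of $F$ and the normalization has invertible derivative at $\gamma$. The inverse function theorem gives $\gamma_p$, and Lemma~\ref{zeros} gives its limits. It applies along the whole segment from $F$ to $F_p$, and produces a continuous family of regular solutions with hyperbolic limits. So indices and signs are preserved.

The components of $a$ and $\eta$ orthogonal to $V$ satisfy $\dot y+ly=0$ and $\dot y+(l-\kappa)y=0$. On $V^\perp$ we have $|l|\geq\lambda$, while $\kappa$ is bounded independently of $p$. These operators are therefore invertible. Hence the components vanish, and the linearized operator is triangular with an invertible block on $V^\perp$. Removing this block changes neither the kernel, the cokernel nor the orientation.

In the same way, the Morse index of $\fa_p$ minus $\dim V^-$ is, up to a constant, the index of a path from $dX(\fa)$ to $l$. The last claim now follows from Proposition~\ref{gauge}.\fin

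\subsection{Compactness in the blow-up}
We shall use the standard argument for convergence to broken trajectories \cite[Section 16.2]{KM}, in the following form. Consider trajectories $\gamma_p$ of $X_p$, with $p\to\infty$, in a fixed compact set. Suppose that in this set the trajectories of $X$ connect finitely many components of the zero set, without cycles. Then a subsequence converges to a broken trajectory. In particular, given neighborhoods of the components, for large $p$ the line is divided into a bounded number of intervals, each of which has bounded length or is mapped by $\gamma_p$ into one of the neighborhoods.

Before blowing up, this applies to $S_p$, by Lemma~\ref{compact}. With Lemma~\ref{zeros}, it shows that $S_p$ has a Morse decomposition into the continuations of the critical orbits of $S$. Let $S^\sigma_p$ be the preimage of $S_p$ in the blow-up of $B\times V$. These sets are not uniformly bounded, since they contain eigenlines with arbitrarily large eigenvalues. We control them by the quantity $\Lambda=\langle l\psi,\psi\rangle$, with $\|\psi\|_0=1$, as in \cite{AN} and \cite[Section 16.3]{KM}.

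\begin{lemma}\label{freq}
For each $R$ there is $C$ such that, for large $p$, every trajectory in $S_p^\sigma$ with
$$\limsup_{t\to-\infty}\Lambda\leq R,\qquad\liminf_{t\to\infty}\Lambda\geq-R$$
is bounded by $C$ in $\hh_{k+1/2}$.
\end{lemma}

\pf Write $l+M_p(x(t))=A+P(t)$, with $A$ constant and symmetric. Put $\Lambda_A=\langle A\psi,\psi\rangle$ and $z=(A-\Lambda_A)\psi$. From \eqref{blow},
\begin{equation}\label{ray}
\dot\Lambda_A=-2\|z\|_0^2-2\langle z,P\psi\rangle\leq-\|z\|_0^2+\|P\|^2,
\end{equation}
where $\|P\|$ is the operator norm on $\hh^\cc_0$.

We claim that $\Lambda(t_2)-\Lambda(t_1)$ is uniformly bounded above for $t_1<t_2$. It suffices to check this on each of the intervals described above for the blow-down $x$.
\begin{itemize}
\item On an interval of bounded length, use \eqref{ray} with $A=l$.
\item Near an irreducible orbit, $\|\Phi\|_0$ is bounded below, so $\Lambda$ is bounded.
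\item Near a reducible $\alpha$, take $A=l+M_p(\alpha_p)$, which is symmetric by (B). Then $\Lambda_A-\Lambda$ is bounded and $\|P\|\leq C\|x-\alpha_p\|_k$. Now use \eqref{ray} and Lemma~\ref{zeros}.
\end{itemize}

By the claim and the hypothesis, $|\Lambda|$ is uniformly bounded. We have
$$\psi=G\big((\Lambda+\langle M_p\psi,\psi\rangle-M_p)\psi\big).$$
Starting from $\|\psi\|_0=1$, property (B) and \eqref{green} give uniform bounds in $\hh_{1/2},\hh_1,\dots,\hh_{k+1/2}$.\fin

The inequality \eqref{ray} also describes the ends of a trajectory in $S^\sigma_p$, or of a precompact trajectory of $X$ over $S$. If the blow-down tends to a reducible, then $\int\|P\|^2<\infty$. So $\Lambda_A$ converges and $z\to0$, which means that $\psi$ approaches an eigenspace of $A$. Over a constant blow-down, $\Lambda_A$ decreases strictly unless $\psi$ is an eigenvector. Thus there are no cycles.

The zeros of $X$ over $\alpha$ are the eigenlines of $D_\alpha\oplus E_h$. Those of $X_p$ over $\alpha_p$ are the eigenlines of $l+M_p(\alpha_p)$ in $V^\cc=V\cap\hh^\cc$. In either case call a zero \emph{high} if its eigenvalue exceeds $\mu_\alpha^+$, and \emph{low} if it is less than $\mu^-_\alpha$. By the choice of $K$, the remaining zeros of $X$ are the middle ones.

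\begin{lemma}\label{order}
Let $\gamma_p$, with $p\to\infty$, be trajectories in $S_p^\sigma$ which do not start high and do not end low. Then a subsequence converges to a broken trajectory in $\{\psi'=0\}$, all of whose zeros are middle.
\end{lemma}

\pf Lemma~\ref{freq} gives a broken limit, which does not start high or end low. Consider any precompact trajectory of $X$ over $S$ with these two properties. If it is irreducible, then $\psi'=0$ by \eqref{dich}. If it is reducible, rescale $\psi$ to a solution $\Phi$ of $\dot\Phi+(l+M)\Phi=0$. Its auxiliary part solves \eqref{aux}. The eigenvalue at $-\infty$ is less than $K$ and the one at $+\infty$ is greater than $-K$, so $\|\Phi\|_0=o(e^{K|t|})$ at both ends. Again \eqref{dich} gives $\psi'=0$. Since $\gr$ does not increase, both ends are middle.

Consequently a trajectory that starts low ends low, and one that starts at a middle zero does not end high. The lemma follows.\fin

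For large $p$ we conclude that $S^\sigma_p$ has a Morse decomposition into three sets. These are an attractor $S_p^{lo}$, a set $S^{mid}_p$ and a repeller $S^{hi}_p$, formed by the zeros of each kind and the trajectories among them. The zeros in $S_p^{mid}$ are the $\fa_p$ of Lemma~\ref{zeros}, and $\gr$ does not increase along its trajectories.

\subsection{Counting trajectories}
Perturb $X_p$ near $S^{mid}_p$, keeping it tangent to the boundary, so that it is regular in the sense of \cite[Section 2.4]{KM}. Perturb $\zeta$ so that it is transverse to all the trajectory spaces. This is done in finite dimensions after $p$ is chosen, and the perturbations can be as small as we like. We extend them to the chart by projecting to $V$. Then \eqref{conv} and Lemmas~\ref{zeros}, \ref{persist} and \ref{order} remain valid for the continuation of $S_p^{mid}$, and we do not change notation.

\begin{proposition}\label{count}
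For large $p$, the map $\gamma\mapsto\gamma_p$ is a sign-preserving bijection from the counted trajectories between middle zeros to the counted trajectories in $S_p^{mid}$, both taken modulo translation in dimension one.
\end{proposition}

\pf Only surjectivity remains. Take a sequence of counted trajectories from $\fa_p$ to $\fb_p$, in dimension $m\in\{1,2\}$, and a broken limit as in Lemma~\ref{order}. If $m=2$, the points at time $0$ converge to a point where $\zeta=0$. By transversality this point lies on a piece whose moduli space has dimension at least two.

Suppose that the trajectories are irreducible. Then $\fa$ is not boundary-stable and $\fb$ is not boundary-unstable. So the first and last pieces are unobstructed, and each lowers $\gr$ by at least one. If there were more than one piece, this would exclude $m=1$. It would also exclude $m=2$. Indeed, the piece meeting $\zeta=0$ lowers $\gr$ by at least two if it is first or last, and by at least one otherwise, so the total would be at least three.

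The limit is therefore unbroken. If it were reducible, it would lie in a reducible moduli space of dimension $m-1$. This is impossible for $m=1$, and contradicts transversality for $m=2$. So it is a counted irreducible trajectory $\gamma$. For a sequence of reducible trajectories the same count applies within $\{s=0\}$, where dimensions simply add.

Since the limit is unbroken, outside a bounded interval the trajectories stay in arbitrarily small neighborhoods of $\fa$ and $\fb$. So they converge to $\gamma$ uniformly on $\rr$, after translation if $m=1$. By the uniqueness in Lemma~\ref{persist}, they are eventually equal to $\gamma_p$.\fin

\section{Floer homologies}\label{sec:hom}

\subsection{Morse theory with boundary}
We use the following finite dimensional result; see \cite[Section 2.4]{KM} and \cite[Chapter 2]{LM}.

\smallskip
\emph{Consider a vector field on a manifold with boundary, tangent to the boundary. Let $S'$ be an isolated invariant set which consists of finitely many hyperbolic zeros and trajectories between them, and on which the field is regular. Let $\zeta$ be a section of a complex line bundle, transverse to the trajectory spaces. Then the complex $\check C$ formed from the counted trajectories in $S'$ is chain homotopy equivalent to the singular complex of an index pair. Its $U$ map corresponds, up to homotopy, to cap product with the Euler class.}
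\smallskip

In \cite{LM} a Lyapunov function is assumed. One exists by \cite{RS}, since regularity excludes cycles. The equivalence is the cellular one. Each interior or boundary-stable zero contributes its unstable cell. Each boundary-unstable zero contributes a half-disc and its flat face, and cancelling these pairs gives the formulas for $\check C$. Thus $\check C$ is the complex associated with the filtration of $S'$ by Morse index, and the isomorphism on homology is natural for maps that respect this filtration.

\subsection{Proof of Theorem~\ref{local}}
We subtract $\dim V^-$ from all degrees, and grade the Borel homology of a space $I$ as the homology of $ES^1_+\wedge_{S^1}I$. For a reducible $\alpha\in S$, let $i_\alpha$ be the Morse index of $\alpha_p$ in the fixed point set. A boundary-stable eigenspace over $\alpha_p$ has $i_\alpha+2e$ unstable directions, where $e$ is the number of smaller eigenvalues in $V^\cc$, with multiplicity. The top middle zero over $\alpha$ is boundary-stable and has degree at least $d-1$.

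First we compare $I(S_p)$ with the blow-up. Before dividing by $S^1$, the preimage of an index pair is an index pair. Let $\tilde I$ be the resulting Conley index. The action on it is free away from the basepoint, with quotient $I(S_p^\sigma)$. Filter the blow-down $\tilde I\to I(S_p)$ by the critical orbits. For an irreducible orbit it is an equivalence. For $\alpha_p$, take as an index pair a product of stable and unstable discs in the real and complex directions. Blowing up replaces the complex factor by a space homotopy equivalent to the unit sphere of $V^\cc$, and does not change the exit set of that factor. So the cofiber is $S^{i_\alpha}\wedge S^{V^\cc}$. Its dimension exceeds the index of the top middle zero by at least two. Hence $\tilde I\to I(S_p)$ is an isomorphism on ordinary and Borel homology in degrees less than $d$.

Next we discard the low and high zeros. Each component of these is a normally hyperbolic projective space in the boundary. A low component repels in the $s$ direction. Its Conley index has the contractible smash factor $[0,1]/\{1\}$, so $I(S_p^{lo})$ is acyclic. The index of a high component is the Thom space of its unstable bundle, whose homology lies in degrees at least $d+1$. It follows that
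$$H^{S^1}_j(J(S))\cong H_j(I(S^\sigma_p))\cong H_j(I(S_p^{mid})),\qquad j<d,$$
compatibly with $U$.

By Proposition~\ref{count}, the Morse complex of $S^{mid}_p$ with its $U$ map is the part of $\check C(S)$ in degrees at most $d$. This proves the first assertion in degrees less than $d$, in homology and in cohomology. Likewise $H_j(J(S))$ is the homology of the circle bundle over an index pair for $S_p^{mid}$. The chain complex of a circle bundle is equivalent to the cone of the cap product with its Euler class. Since $d$ is arbitrary, this proves the last assertion.

It remains to check compatibility. Given finitely many pairs $(S,d)$, we can use one chart, one $K$ and one $p$ for all of them. The attractor and repeller maps respect the filtrations, and induce the inclusions and projections of the complexes. The filtrations persist when $K$ is increased or $p$ is moved along a segment, and continuation matches the generators.

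To enlarge $V$ by an eigenspace, note that the old blow-up is an invariant submanifold of the new one. The identification of Borel homologies is induced by the inclusion if the eigenvalue is positive, and by the Gysin map of the submanifold if it is negative. Index filtrations restrict to the submanifold, so both maps are filtered. At a middle zero the new directions are all stable in the first case and all unstable in the second, so generators are again matched.

The only remaining choice is that of the signs in Proposition~\ref{gauge}. For each finite collection of pairs $(S,d)$ there is a finite, nonempty set of valid choices. A diagonal argument gives a choice that is valid for the whole countable family and for all $d$.\fin

\subsection{CoBorel and Tate homology}

\begin{proposition}\label{flavors}
There are isomorphisms of $\zz[U]$-modules
$$cH_*^{S^1}(J(S))\cong H_*(\hat C(S)),\qquad tH^{S^1}_*(J(S))\cong H_*(\bar C(S)),$$
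with the same naturality as in Theorem~\ref{local}.
\end{proposition}

\pf The coBorel homology of a finite spectrum is the Borel cohomology of its dual. Up to suspension, the dual of $J(S)$ is the spectrum of $S$ for the reversed flow. The complex $\check C$ of the reversed flow is dual to $\hat C(S)$ \cite[Section 22.5]{KM}. So the first isomorphism follows from Theorem~\ref{local}.

The map $U$ is locally nilpotent on Borel homology and invertible on Tate homology. The exact sequence relating the three theories then gives $tH^{S^1}_*=U^{-1}cH^{S^1}_*$. Similarly, $U$ is locally nilpotent on $\check C(S)$, which is bounded below. It is invertible on $H_*(\bar C(S))$: in the finite filtration by $CSD$, it sends each eigenline over $\alpha$ to plus or minus the next lower one. Hence $H_*(\bar C(S))=U^{-1}H_*(\hat C(S))$.\fin

\noindent{\bf Proof of Theorem~\ref{main}(c).} For torsion $\spc$, apply Theorem~\ref{local} and Proposition~\ref{flavors} to the union of all bounded trajectories.

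For nontorsion $\spc$, take the perturbation small, so that there are no reducibles. The generator of the deck group shifts $\gr$ by $\ell$. So the degree $j$ part of the complex on the cover is the part of the usual complex in degree $j$ modulo $\ell$. In particular, only finitely many critical orbits lie in any bounded range of degrees. In such a range the complexes of $S(v,w)$, and the homologies of $J(v,w)$, are constant for $v\ll0\ll w$. The result follows by taking limits.\fin

\section{Nonexact perturbations}

We are now in case (II), with $A_0$ and the balanced $2$-form chosen as in \cite{KLS1}. There is no auxiliary spinor, and our approximate flows include theirs. In \cite[Section 5]{KLS1} they construct an increasing sequence of bounded isolating sets $J_m^+$, cut out by level sets which the flow crosses inward. The invariant set $S_m$ of $J^+_m$ contains all bounded trajectories that start at its critical points, and every bounded trajectory lies in some $S_m$. Up to a fixed suspension, $\unf(Y,\spc)$ is the direct system of attractor maps
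$$J(S_1)\to J(S_2)\to\cdots.$$

\noindent{\bf Proof of Theorem~\ref{unfolded}.} The union of the complexes $\check C(S_m)$ is the complex on the cover with deck group $H^1(Y;\zz)$. This is by definition the complex with coefficients in $\zz[H^1(Y;\zz)]$. The same holds for $\hat C$ and $\bar C$. Take direct limits in Theorem~\ref{local} and Proposition~\ref{flavors}.\fin

\noindent{\bf Proof of Corollary~\ref{conj}.} When $b_1=1$ and $\spc$ is nontorsion, $\unf$ is equivalent to $\swf_0$ \cite[Section 1]{KLS1}. The deck group shifts degrees by $\ell$, so the twisted groups in degree $j$ are the untwisted groups of $(Y,\spc,c_b)$ in degree $j$ modulo $\ell$. By \cite[Theorem 1.4]{KLT}, the groups $\hto$, $\hfrom$, $\hbarr$ and $\htil$ of $(Y,\spc,c_b)$ are isomorphic to $HF^+$, $HF^-$, $HF^\infty$ and $\widehat{HF}$. (The cones of $U$ on $\check C$ and on $\hat C$ have the same homology, because $U$ is invertible on $\hbarr$.) So Theorem~\ref{unfolded} gives the three equivariant statements for $\swf_0$.

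Each critical orbit contributes to ordinary homology, and to the homology of the cone of $U$, in at most two degrees. The deck group shifts these degrees by $\ell$. So in each degree both direct systems are eventually constant, and the last part of Theorem~\ref{local} gives $H_j(\swf_0)\cong\widehat{HF}_j$. Finally, $\swf_0\to\swf$ is an isomorphism on ordinary and Borel homology, by \cite[Theorem 1(b)]{PFP}.\fin

\appendix
\section{Gauge fixing and orientations}

We prove Proposition~\ref{gauge}; for $b_1=0$, compare \cite[Chapter 5]{LM}. The index of $\del_t+dX(\gamma)$ depends only on the endpoints. So we may take $\gamma$ in $\Sigma=\oo\cap\{\psi'=0\}$, over $B_0$. We compare $\del_t+dX(\gamma)$ with the operator $Q_\gamma$ of \cite[Section 14.4]{KM}, which consists of the linearized four-dimensional equations and a gauge fixing condition.

By elliptic regularity the Sobolev exponent does not matter. If $\gamma$ is not a trajectory, we take it to be constant near the ends. The decompositions below then hold up to terms of order zero which involve $\dot\gamma+X(\gamma)$. These have compact support, and can be removed by a linear homotopy.

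\smallskip
\noindent\emph{The auxiliary directions.} Since $\Sigma$ is invariant, $\del_t+dX$ is triangular. One block is $\del_t+d(X|_\Sigma)$, and the other is the complex-linear operator $\nabla^\Pi_t+E-\kappa$. The latter commutes with $\Pi$. If $\sup|\kappa|<K$, its symmetric part is positive definite on the image of $\Pi$ and negative definite on the kernel, so it is invertible. This applies on $Z$. For other paths it is homotopic to an invertible operator through complex-linear Fredholm operators. So it has index zero, and a complex orientation which is the canonical one when it is invertible.

\smallskip
\noindent\emph{The gauge directions.} Let $\mathbf d$ be the infinitesimal action of the gauge group of $Y$ on the blown-up configuration space. A configuration on $\rr\times Y$ is a path $\gamma$ together with a temporal component $\beta$ of the connection, and the equations read
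$$\dot\gamma+(\mathrm{grad}\,CSD)^\sigma(\gamma)+\mathbf d\beta=0.$$
The set $\Sigma$ lifts to a slice for the free action of the identity component of the gauge group. For $\gamma$ in the slice, the component of this equation along the orbit determines $\beta$, and the other component is $\dot\gamma+X(\gamma)=0$. This identifies the moduli spaces.

Now restrict $Q_\gamma$ to the variations $(\mathbf d\vartheta,\beta_1)$ whose first component is tangent to the orbits. The linearized equations annihilate the infinitesimal gauge transformation $(\mathbf d\vartheta,-\dot\vartheta)$. So they send $(\mathbf d\vartheta,\beta_1)$ to $\mathbf d(\dot\vartheta+\beta_1)$, which is again tangent to the orbits. Thus $Q_\gamma$ is triangular. The quotient block is $\del_t+d(X|_\Sigma)$, and the other block is
$$(\vartheta,\beta_1)\mapsto(\dot\vartheta+\beta_1,\ \dot\beta_1+\mathbf d^\dagger\mathbf d\,\vartheta).$$
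Here $\mathbf d^\dagger$ is the gauge fixing operator of \cite{KM}, and
$$\mathbf d^\dagger\mathbf d\,\vartheta=d^*d\vartheta+s^2|\psi|^2\vartheta+|\psi|^2\,\mathrm{mean}(|\psi|^2\vartheta)$$
is positive definite at every configuration. So this block has no spectral flow, and has index zero. An element of its kernel satisfies $-\ddot\vartheta+\mathbf d^\dagger\mathbf d\,\vartheta=0$, and hence vanishes. The block is therefore invertible for every path.

It follows that $Q_\gamma$ and $\del_t+dX(\gamma)$ have the same index, and that their kernels and cokernels agree along counted trajectories. The same argument works within $\{s=0\}$. For the constant path at a middle zero, $Q_\gamma$ is invertible by admissibility. Hence so is $\del_t+dX$, and the zero is hyperbolic.

\smallskip
\noindent\emph{Orientations.} We have identified the determinant lines of the two operators, continuously in $\gamma$ and compatibly with concatenation. Both systems of orientations respect concatenation. So they differ by a sign $\varepsilon(\gamma)$, which is multiplicative and depends only on the homotopy class of $\gamma$. If $\varepsilon=1$ on loops, we can remove it by changing the choices at the zeros. Over $B_0$, the space $\Sigma$ is a bundle with convex fibers, by the choice of $\Upsilon$. So there is nothing more to prove when $\Gamma=0$, and in general it suffices to consider loops in $\{s=0\}$.

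Along such a loop, the convention of \cite[Section 20.3]{KM} is to deform $Q_\gamma$ to the sum of a constant operator on forms and a complex-linear operator on spinors, and to use the complex orientation. Our convention is to contract the loop of operators $dX$ within a convex set. We may first deform it to the sum of a constant operator in $(h,a,s)$ and a complex-linear one in $\eta$, and then contract through operators of this type. So ours is also the complex orientation. The two decompositions differ by the auxiliary block, which is complex, and by the gauge block, which can be made constant through invertible operators by deforming $\mathbf d^\dagger\mathbf d$ linearly. They also group differently the directions $\del_s$ and $i\psi$, but these span the complex line $\cc\psi$, which is trivialized along the loop. Hence $\varepsilon=1$.

In both theories the signs of reducible trajectories are obtained from these orientations and the direction $\del_s$ by the same rule, so they agree as well.\fin

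\end{document}
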